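\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[The insulated conductivity problem]{Optimal gradient estimates for the insulated conductivity problem with $p$-Laplacian}
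\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two insulators at distance $\varepsilon$ in a matrix governed by the $p$-Laplace equation. For every $p>1$ we prove that the optimal blow-up rate of the gradient is $\varepsilon^{(\alpha-1)/2}$, where $\alpha\in(0,1)$ is determined by an explicit first order boundary value problem. The result holds for arbitrary relatively strictly convex inclusions in dimension three, and for umbilical gaps, such as the gap between two balls, in every dimension $n\ge4$. Neither the upper nor the lower bound loses anything in the exponent.
\end{abstract}

\maketitle

\section{Introduction and Main results}

When two inclusions in a high-contrast composite almost touch, the field between them can be very large, and its size bears on the failure of the material \cite{BASL}. This article concerns insulating inclusions in a matrix where the current is proportional to $|E|^{p-2}E$, with $E$ the electric field and $p>1$. Our aim is to find the exact rate at which the field blows up.

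Let $n\ge3$, let $\Omega\subset\bR^n$ be a bounded $C^2$ domain, and let $\cD_1^0,\cD_2^0\Subset\Omega$ be $C^{2,\gamma_0}$ open sets, $0<\gamma_0<1$, whose closures meet only at the origin. Write $x=(x',x_n)$, $\cD_1=\cD_1^0+(0',\varepsilon/2)$, $\cD_2=\cD_2^0-(0',\varepsilon/2)$, and $\widetilde\Omega=\Omega\setminus\overline{\cD_1\cup\cD_2}$. The potential solves
\begin{equation}\label{global}
\dv(|Du|^{p-2}Du)=0\ \text{ in }\widetilde\Omega,\qquad
\partial_\nu u=0\ \text{ on }\partial\cD_1\cup\partial\cD_2,\qquad
u=\varphi\ \text{ on }\partial\Omega .
\end{equation}

The rates for $p=2$ are known. In the plane the rate is $\varepsilon^{-1/2}$ \cite{AKL}, and Bao, Li, and Yin \cite{BLY} proved this upper bound in all dimensions. It was improved by Li and Yang \cite{LY} for $n\ge3$ and by Weinkove \cite{We} for $n\ge4$. Dong, Li, and Yang found the optimal exponent, first for umbilical gaps \cite{DLY1} and then in general \cite{DLY2}; the endpoint estimate in the general case is due to Li and Zhao \cite{LZ}. The proofs in \cite{DLY1,DLY2} rest on eigenfunction expansions on $\bS^{n-2}$. A proof for two balls by the maximum principle was recently given in \cite{Ch}.

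For $p\neq2$ and perfect conductors, the optimal rates were found in \cite{GN,CS}, and Dong, Yang, and Zhu \cite{DYZ2} obtained the leading term of the gradient. Much less is known for insulators. In \cite{DYZ1} the same authors identified the critical exponent when $n=2$. When $n\ge3$ they proved an upper bound $\varepsilon^{-1/2+\sigma}$ for some $\sigma>0$, explicit bounds for large $n$, and the bound $\varepsilon^{-a}$ for all $a>n/(2(p-1))$ when $p>n+1$. See also \cite{CZ}. We know of no sharp exponent in the literature for $p\ne2$ and $n\ge3$, and refer to the survey \cite[Section 3.2]{DY} for the state of this problem.

We assume that near the origin the two boundaries are the graphs
$$
\Gamma_+=\{x_n=\varepsilon/2+h_1(x'),\ |x'|<1\},\qquad \Gamma_-=\{x_n=-\varepsilon/2+h_2(x'),\ |x'|<1\},
$$
where, for some positive constants $c_1,c_2$,
\begin{equation}\label{h}
h_i(0')=0,\quad Dh_i(0')=0,\quad h_1-h_2\ge c_1|x'|^2,\quad \|h_i\|_{C^{2,\gamma_0}}\le c_2 .
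\end{equation}
After a rotation,
$$
h_1-h_2=Q+O(|x'|^{2+\gamma_0}),\qquad Q(x')=\sum_{i=1}^{n-1}\mu_ix_i^2,\qquad \mu_1\ge\dots\ge\mu_{n-1}>0 .
$$
Our standing assumption is that
\begin{equation}\label{hyp}
\text{either}\quad n=3,\qquad\text{or}\quad n\ge4\ \text{ and }\ \mu_1=\dots=\mu_{n-1}.
\end{equation}
Let $\Omega_{x_0,r}$ be the region between $\Gamma_\pm$ where $|x'-x_0'|<r$, and let $\Omega_r=\Omega_{0,r}$. The local problem is
\begin{equation}\label{local}
\dv(|Du|^{p-2}Du)=0\quad\text{in }\Omega_1,\qquad \partial_\nu u=0\quad\text{on }\Gamma_+\cup\Gamma_- .
\end{equation}
Its behavior is governed by the \emph{reduced equation} in $\bR^{n-1}$,
\begin{equation}\label{red}
\dv\big(Q\,|Dv|^{p-2}Dv\big)=0 .
\end{equation}
There is exactly one $\alpha>0$ for which \eqref{red} has a solution $V$ that is homogeneous of degree $\alpha$, odd in $x_1$, and positive for $x_1>0$. It lies in $(0,1)$ and is found from the first order equation \eqref{ode}; see Lemma \ref{lem:V}.

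\begin{theorem}\label{thm:upper}
Let $p>1$, $\varepsilon\in(0,1/4)$, and assume \eqref{h} and \eqref{hyp}. If $u\in W^{1,p}(\Omega_1)$ solves \eqref{local}, then
$$
|Du(x)|\le C\,(\varepsilon+|x'|^2)^{\frac{\alpha-1}{2}}\osc_{\Omega_1}u\qquad\text{for }x\in\Omega_{1/2},
$$
where $C$ depends only on $n$, $p$, $\gamma_0$, $c_1$, $c_2$, and $Q$.
\end{theorem}

The next theorem applies to balls and to ellipsoids. It therefore shows that the rate is attained for every $p$ and every $Q$ allowed above.

\begin{theorem}\label{thm:lower}
Let $p>1$ and assume \eqref{h} and \eqref{hyp}. Let $\Omega$ be a ball centered at the origin, let $\cD_1^0,\cD_2^0$ be convex and symmetric about $\{x_1=0\}$, and let $u$ solve \eqref{global} with $\varphi=x_1$. Then there is $C$ independent of $\varepsilon$ such that, for all small $\varepsilon$,
$$
\|Du\|_{L^\infty(\Omega_{C\sqrt\varepsilon})}\ge C^{-1}\varepsilon^{\frac{\alpha-1}{2}} .
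$$
\end{theorem}

\begin{remark}
For $p=2$ and an umbilical gap, $\alpha(\alpha+n-1)=n-2$, as in \cite{DLY1}. In all cases $(1-\alpha)/2\le1/(p-1)$. When $n=3$, comparison in \eqref{ode} shows that $\alpha$ is strictly decreasing in $\mu_1/\mu_2$, so anisotropy strengthens the singularity for every $p$. Non-umbilical gaps with $n\ge4$ and $p\neq2$ are not covered here.
\end{remark}

As in \cite{DLY1}, we compare $u$ with solutions of the reduced equation. The main difficulty is that these can no longer be expanded in modes. The following monotonicity statement takes the place of the expansion. Here and below, $B_r$ is the ball of radius $r$ about the origin of $\bR^{n-1}$.

\begin{proposition}\label{prop:key}
Assume \eqref{hyp}. To each solution $v$ of \eqref{red} in $B_R$ one can assign numbers $\cN_r(v)$, $0<r\le R/2$, with the following properties, where $C,\sigma>0$ depend only on $n$, $p$, and $Q$.
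\begin{itemize}
\item[(a)] $\cN_r(v)$ is nondecreasing in $r$.
\item[(b)] $C^{-1}\osc_{B_r}v\le r^\alpha\cN_r(v)\le C\osc_{B_{2r}}v$.
\item[(c)] If two solutions $v,w$ have oscillation at most $M$ in $B_{2r}$, and $|v-w|\le\eta M$ there, then $r^\alpha|\cN_r(v)-\cN_r(w)|\le C\eta^\sigma M$.
\end{itemize}
\end{proposition}

For $n\ge4$ we prove this by a maximum principle for $v(x)-v(y)$. Doubling of variables is due to Ishii and Lions \cite{IL}, and its use with a sharp model solution follows Andrews and Clutterbuck \cite{AC}. What is new is the comparison function. For $p>2$ it is obtained by continuing the angular part of $V$ to complex angles, which solves the two-dimensional part of the doubled equation exactly. For $n=3$ we use the scalar elliptic equation satisfied by the direction of $Dv$, together with a level set argument of Rad\'o--Kneser type (cf.\ \cite{AS}). This needs no rotational symmetry. Finally, the $C^{1,\sigma}$ estimate of \cite{DYZ2} lets us approximate $u$ by a solution of \eqref{red} at each dyadic scale, with errors whose sum over all scales is bounded.

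Section \ref{sec:pre} constructs $V$ and proves the approximation lemma. Proposition \ref{prop:key} is proved in Sections \ref{sec:two} and \ref{sec:bar} for $n\ge4$, and in Section \ref{sec:plane} for $n=3$. Both theorems are deduced in Section \ref{sec:proofs}. One computation is deferred to the Appendix.

\section{Preliminaries}\label{sec:pre}

We set
$$
P=p-1,\qquad\kappa=n+1-p,\qquad\beta=\kappa+P\alpha=n-P(1-\alpha).
$$
The constants $C$, $c$ and the small exponent $\sigma>0$ may change from line to line.

\begin{lemma}[{\cite[Theorem 1.1]{DYZ1}, \cite[Proposition 1.5, Remark 1.6]{DYZ2}}]\label{lem:known}
Let $u$ solve \eqref{local}, and let $\rho=(\varepsilon+|x'|^2)^{1/2}$. Then
\begin{align*}
|Du(x)|&\le C\rho^{-1}\osc_{\Omega_{x,\rho/4}}u&&\text{for }x\in\Omega_{1/2},\\
[Du]_{C^\sigma(\Omega_{x,\rho/4})}&\le C\rho^{-\sigma}\|Du\|_{L^\infty(\Omega_{x,\rho/2})}&&\text{for }x\in\Omega_{1/4},
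\end{align*}
where $C$ and $\sigma$ depend only on $n$, $p$, $c_1$, and $c_2$.
\end{lemma}

The weight $Q$ is $p$-admissible, and solutions of \eqref{red} are understood in the weighted space $H^{1,p}_{\rm loc}$ of \cite{HKM}. By \cite[Chapters 3 and 6]{HKM}, they are continuous and obey the comparison principle, and a locally bounded sequence of solutions has a subsequence converging locally uniformly to a solution. Away from the origin they satisfy the classical $C^{1,\sigma}$ estimates, and they are analytic where $Dv\ne0$. When discussing \eqref{red} we write $x$ for $x'$. In the variables $t=\log|x|$ and $x/|x|$, it is the $p$-Laplace equation on $\bR\times\bS^{n-2}$ with weight $e^{\kappa t}Q|_{\bS^{n-2}}$. We write $\nabla$ for the gradient on this cylinder.

Let $\sin\theta=x_1/|x|$. For a function $e^{\gamma t}\phi(\theta)$, put $\tan\chi=\gamma\phi/\phi'$. Then \eqref{red} becomes
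\begin{equation}\label{ode}
(P\cos^2\chi+\sin^2\chi)\,\chi'=P\gamma+\kappa\sin^2\chi+b(\theta)\sin\chi\cos\chi,
\end{equation}
where
$$
b=\big(\log(\mu_1\sin^2\theta+\mu_2\cos^2\theta)\big)'\quad\text{if }n=3,\qquad b=-(n-3)\tan\theta\quad\text{if }n\ge4 .
$$
Separable solutions of this kind are classical for the $p$-Laplacian; see \cite{To}.

\begin{lemma}\label{lem:V}
There is $\alpha\in(0,1)$, with $\beta\ge n-2$, such that \eqref{ode} with $\gamma=\alpha$ has an analytic solution on $[0,\pi/2]$ satisfying
$$
\chi(0)=0,\qquad\chi(\pi/2)=\pi/2,\qquad 0<\chi<\pi/2\ \text{ on }(0,\pi/2).
$$
Moreover $\chi'(0)=\alpha$ and $\chi'(\pi/2)=\beta/(n-2)$. The corresponding odd function $V=|x|^\alpha\phi(\theta)$, $\phi'(0)=1$, solves \eqref{red} in $\bR^{n-1}$ and has no critical points in $\bR^{n-1}\setminus\{0\}$. The degree $\alpha$ is unique and depends continuously on $p$.
\end{lemma}

\begin{proof}
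For $\gamma\in[0,1]$ let $\chi$ be the analytic solution with $\chi(\pi/2)=\pi/2$. For $n\ge4$ this is a Briot--Bouquet singular point with exponent $3-n<0$, so the solution exists, is unique, and is analytic in $(\gamma,p)$ \cite{Hi}. It satisfies $(n-2)\chi'(\pi/2)=n-P(1-\gamma)$. At a point where $\chi=\theta\in(0,\pi/2)$, the sign of $\chi'-1$ is that of
$$
(n-1)\sin^2\theta+b\sin\theta\cos\theta-P(1-\gamma).
$$
The first two terms add up to $2\mu_1x_1^2/Q(x)\in(0,2)$. Hence $\chi(0)<0$ if $\gamma=1$, and $\chi(0)>0$ if $P(1-\gamma)>2$. Also $\chi(0)>0$ if $\gamma=0$, since then $0$ is a solution. So $\chi(0)=0$ for some $\gamma=\alpha\in(0,1)$ with $P(1-\alpha)\le2$, that is, $\beta\ge n-2$. As $\alpha,\beta>0$, the values $0$ and $\pi/2$ can only be crossed upwards.

Solving $\phi'=\alpha\phi\cot\chi$ and reflecting gives a smooth solution $V$ in $\bR^{n-1}\setminus\{0\}$. Its energy in $B_r$ is $O(r^{\alpha+\beta})$ and its absolute flux through $\partial B_r$ is $O(r^\beta)$, so it is a solution across the origin. If two odd solutions, positive for $x_1>0$, had degrees $\alpha_1<\alpha_2$, then the Hopf lemma and comparison in a half ball would give $V_1\le CV_2$ there, which fails near $0$. Continuity in $p$ follows from uniqueness.
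\end{proof}

For a solution $u$ of \eqref{local}, put $M(r)=\osc_{\Omega_r}u$ and $e(r)=r+\sqrt\varepsilon/r$.

\begin{lemma}\label{lem:approx}
Let $\sqrt\varepsilon\le r\le1/64$. Let $v$ solve \eqref{red} in $B_{8r}$ with the boundary values of $\bar u(x')=u(x',\varepsilon/2+h_1(x'))$. Then
$$
|u(x)-v(x')|\le Ce(r)^\sigma M(16r)\qquad\text{for }x\in\overline{\Omega_{2r}}\setminus\Omega_{r/2}.
$$
\end{lemma}

\begin{proof}
We may assume that $M(16r)=1$ and that $e=e(r)$ is small. Put $R=8r$ and $w(y)=\bar u(Ry)$, and rescale $v$ to $B_1$. Let $e\le\rho\le1/100$. By Lemma \ref{lem:known} and the boundary condition on $\Gamma_+$,
\begin{equation}\label{fiber}
|Dw(y)|\le C/\rho,\quad|RDu(x)-(Dw(y),0)|\le Ce^\sigma/\rho\qquad\text{if }x'=Ry,\ \rho\le|y|\le1 .
\end{equation}
The height of the gap over $Ry$ is $R^2(Q(y)+O(e^{\gamma_0}))$. Write $A(\xi)=|\xi|^{p-2}\xi$. Testing \eqref{local} with a function of $x'$, we get, for some fixed $N$,
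\begin{equation}\label{weak}
\Big|\int_{B_1}QA(Dw)\cdot D\zeta\Big|\le Ce^\sigma\rho^{-N}\int_{B_1}|D\zeta|
\end{equation}
for all $\zeta\in W_0^{1,p}(B_1)$ which are constant in $B_\rho$.

For $s\ge\sqrt\varepsilon$, the set $\Omega_{2s}\setminus\Omega_s$ is uniformly bi-Lipschitz to $(B_{2s}\setminus B_s)\times(0,s^2)$, which is connected since $n\ge3$. The Caccioppoli and Poincar\'e inequalities give $\int_{\Omega_s}|Du|^p\le C\int_{\Omega_{2s}\setminus\Omega_s}|Du|^p$. Filling the hole and iterating, we obtain $\int_{\Omega_{2\rho R}}|Du|^p\le C\rho^{\sigma_0}R^{n+1-p}$ for some $\sigma_0>0$. The same argument applies to $v$, whose energy is bounded because its boundary values are uniformly Lipschitz. With \eqref{fiber} this yields
\begin{equation}\label{hole}
\int_{B_{2\rho}\setminus B_\rho}Q(|Dw|^p+|Dv|^p)\le C\rho^{\sigma_0}+Ce^\sigma\rho^{-N}.
\end{equation}
Let $m$ be the mean of $w-v$ on $B_{2\rho}\setminus B_\rho$, and let $\eta$ be a standard cutoff equal to $0$ in $B_\rho$ and to $1$ outside $B_{2\rho}$. Use $\zeta=m+\eta(w-v-m)$ in \eqref{weak} and in the equation of $v$. By \eqref{hole} and the Poincar\'e inequality, with a larger $N$,
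$$
\int_{B_1\setminus B_{2\rho}}Q\,(A(Dw)-A(Dv))\cdot(Dw-Dv)\le C\rho^{\sigma_0}+Ce^\sigma\rho^{-N}.
$$
Take $\rho$ to be a small power of $e$. The monotonicity of $A$ and $w=v$ on $\partial B_1$ give $\|w-v\|_{L^p(B_1\setminus B_{1/32})}\le Ce^\sigma$. Both functions are uniformly Lipschitz in $B_{1/2}\setminus B_{1/32}$, so $|w-v|\le Ce^\sigma$ there. Finally, $|u-\bar u|\le CR$ over this annulus.
\end{proof}

\section{A two-point maximum principle}\label{sec:two}

In this section and the next, $n\ge4$ and $Q=|x|^2$. We start with a non-sharp estimate, which is needed only to rule out contact at the origin.

\begin{lemma}\label{lem:flux}
If $p>3$ and $v$ solves \eqref{red} near $0$, then $v(x)-v(0)=O(|x|^{\frac{p-3}{p-1}})$.
\end{lemma}

\begin{proof}
Replace $Q$ by $a=\delta+|x|^2$, keeping the boundary values of $v$ on a small sphere $\partial B_r$. As $\delta\to0$, the solutions $v_\delta$ form a minimizing sequence for the original energy, so they converge to $v$. The function $g=\log(a|Dv_\delta|^P)$ is bounded above on $\partial B_{r/2}$, uniformly in $\delta$. It suffices to show that $g$ has no interior maximum, for then $|Dv|\le C|x|^{-2/P}$.

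Let $\ell=\log|Dv_\delta|$, $\nu=Dv_\delta/|Dv_\delta|$, $H=\dv\nu$, and let the subscript $T$ refer to $\nu^\perp$. The equation reads $H=-\nu\cdot Dg$. Taking the divergence of $D_\nu\nu=D_T\ell$ gives
$$
\tr_TD^2\ell=\nu\cdot DH+\tr\big((D\nu)^2\big)+|D_T\ell|^2+H\,\nu\cdot D\ell,
$$
where $\tr((D\nu)^2)$ is the squared norm of the second fundamental form of the level set. At a maximum of $g$ we have $H=0$ and $\nu\cdot DH=-D^2g(\nu,\nu)\ge0$. Thus $\tr_TD^2g\ge\tr_TD^2\log a\ge2(n-2)/a-4|x|^2/a^2>0$, a contradiction.
\end{proof}

Let $S=\{\omega=s+i\theta:|\theta|<\pi/2\}$. For a real function $\psi$ on $S\setminus\{0\}$, write $D^2\psi[\zeta]$ for its second derivative in the direction $\zeta\in\mathbb C$, and set
$$
z=\psi_s-i\psi_\theta,\qquad Z=z^2-\alpha^2,\qquad
K_\pm(\theta)=\frac{(\alpha^2+|z|^2)\cos2\theta\pm|Z|}{|Z|^2\sin2\theta},
$$
$$
\cP=P\Big(1+D^2\psi\Big[\frac zZ\Big]\Big)+D^2\psi\Big[\frac{i\alpha}Z\Big]-\kappa\alpha\re\frac1Z,\qquad
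\cH=\cP+(n-3)\psi_\theta K_-(\theta).
$$
We call $\psi$ a \emph{barrier} if it is even in $s$ and in $\theta$, and the following hold.
\begin{itemize}
\item[(B1)] $\psi-\log|\omega|$ is bounded near $0$, and $z$ is bounded away from $0\in S$. Moreover $Z\ne0$, and $\psi_\theta>0$ for $\theta>0$.
\item[(B2)] $\cH\le0$ for $\theta>0$, and $\cP<0$ for $\theta=0$.
\item[(B3)] As $s\to+\infty$, $z$ tends uniformly to a real number $z_\infty\ge\alpha$. If $z_\infty=\alpha$, then $p\ge4$ and $z(s)-\alpha\ge e^{-2\lambda s}$ for large real $s$ and some $0<\lambda<\frac{p-3}{p-1}$.
\end{itemize}
In (B1) the bound on $z$ is an upper bound for $|z|$ outside each neighborhood of $\omega=0$. We require $\psi$ to be smooth, or of the form $F\circ L$ with $L$ smooth and $F\in C^1$ piecewise $C^2$. In the latter case (B2) must hold for both one-sided values of $F''$, and the larger one is used when $\psi$ is bounded from above.

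\begin{proposition}\label{prop:barrier}
A barrier exists for every $n\ge4$ and $p>1$.
\end{proposition}

This is proved in Section \ref{sec:bar}. Given $x,y\ne0$, let $2s=\log(|x|/|y|)$, let $2\theta\in[0,\pi]$ be the angle between $x$ and $y$, and define
$$
\Phi(x,y)=(|x||y|)^{\alpha/2}e^{\psi(s,\theta)}.
$$
By (B1) and (B3), $\Phi$ extends continuously, with values in $[0,\infty]$, to all $(x,y)\ne(0,0)$. We put $\Phi(0,0)=0$. The same conditions give
\begin{equation}\label{Phi}
\Phi(x,y)\ge c\max\{|x|,|y|\}^{\alpha-1}|x-y| .
\end{equation}
Define
$$
\cN_r(v)=\sup\Big\{\frac{v(x)-v(y)}{\Phi(x,y)}:\ x\ne y,\ \max\{|x|,|y|\}=r\Big\}.
$$

\begin{lemma}\label{lem:two}
If $v$ solves \eqref{red} near $\overline{B_r}$ and is not constant in $B_r$, then $v(x)-v(y)\le\cN_r(v)\Phi(x,y)$ for all $x,y\in\overline{B_r}$.
\end{lemma}

\begin{proof}
Let $\cN=\cN_r(v)>0$ and suppose the claim fails. For small $\delta>0$, define $\Phi_\delta$ like $\Phi$, with $\psi(s,\theta-\delta)$ in place of $\psi(s,\theta)$. For each $m$ we have $\min\{\Phi_\delta,m\}\to\min\{\Phi,m\}$ uniformly. So for small $\delta$, the function $v(x)-v(y)-\cN\Phi_\delta(x,y)$ has a positive maximum at some $(x,y)\in B_r\times B_r$. By uniform continuity of $v$, we have $x\ne y$ and $\Phi_\delta(x,y)>0$ there.

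\emph{Step 1: degenerate positions.} Suppose $y=0$. Then $\Phi_\delta(x,0)<\infty$, so $z_\infty=\alpha$. Take small $\tilde y$ at angle $2\delta$ from $x$. Maximality and (B3) give
$$
v(\tilde y)-v(0)\ge\cN\big(\Phi_\delta(x,0)-\Phi_\delta(x,\tilde y)\big)\ge c|\tilde y|^\lambda,
$$
contrary to Lemma \ref{lem:flux}. Similarly $x\ne0$. If $\theta\in\{0,\pi/2\}$, then by (B1), $\Phi_\delta$ decreases at a linear rate when $x$ is rotated in any direction. This is impossible, because $v$ is differentiable at $x$.

\emph{Step 2: second variations.} On the product of $\bR$ with the great circle through $x/|x|$ and $y/|y|$, write the two points as $(t_1,\theta_1)$ and $(t_2,-\theta_2)$, with $\theta_1+\theta_2=2\theta$. Put $z_j=t_j+i\theta_j$, so that $\omega=(z_1-\bar z_2)/2$. Let $v_1=v$ near $x$ and $v_2=-v$ near $y$. Multiplying $v$ by a constant, we may assume $\cN\Phi_\delta=2$ at the maximum. The gradients of $v_1$ and $v_2$ are then tangent to this plane, and equal
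$$
\xi_1=\alpha+\bar z,\qquad\xi_2=\alpha-z,
$$
where $z$ and the derivatives of $\psi$ are taken at $(s,\theta-\delta)$. They do not vanish. So each $v_j$ is smooth near its point and satisfies
\begin{equation}\label{nondiv}
P\,\nabla^2v_j\big[1/\bar\xi_j\big]+\nabla^2v_j\big[i/\bar\xi_j\big]+\sum_{l=1}^{n-3}\nabla^2v_j\big[e_l/|\xi_j|\big]+\kappa\re(1/\xi_j)=0,
\end{equation}
where the $e_l$ are orthonormal and normal to the great circle.

Move both points along geodesics. If $\dot z_j=1/\bar\xi_j$, then $\dot\omega=z/Z$ and $\log\Phi_\delta$ has derivative $1$. If $\dot z_j=i/\bar\xi_j$, then $\dot\omega=-i\alpha/Z$ and that derivative is $0$. If the velocities are $e_l/|\xi_1|$ and $\mp e_l/|\xi_2|$, the spherical law of cosines gives $\dot\theta=0$ and $\ddot\theta=K_\pm(\theta)$. In each case the second derivative of $v_1+v_2$ is at most that of $\cN\Phi_\delta$. Add the two equations \eqref{nondiv}, and note that $\re(1/\xi_1+1/\xi_2)=-2\alpha\re(1/Z)$. We obtain, for both signs,
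\begin{equation}\label{contact}
0\le\cP+(n-3)\psi_\theta K_\pm(\theta).
\end{equation}

\emph{Step 3: contradiction.} Since $\alpha^2+|z|^2\ge|Z|$, the function $K_-$ is strictly decreasing for fixed $z$. If $\theta>\delta$, then \eqref{contact} gives $\cH>0$ at $(s,\theta-\delta)$. If $\theta=\delta$, it gives $\cP\ge0$ at $(s,0)$. If $\theta<\delta$, then $\psi_\theta<0$ and
$$
-|Z|K_+(\theta)\le-\cot\theta<-\tan(\delta-\theta)\le|Z|K_-(\delta-\theta),
$$
so by evenness $\cH>0$ at $(s,\delta-\theta)$. Each case contradicts (B2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} for $n\ge4$]
Lemma \ref{lem:two} gives (a). The first inequality in (b) follows from the maximum principle. By \eqref{Phi}, $\cN_r$ is a seminorm with
$$
r^\alpha\cN_r(f)\le C\osc_{B_r}f+Cr\|Df\|_{L^\infty(B_r\setminus B_{r/2})}.
$$
The $C^{1,\sigma}$ estimate on annuli now gives the rest of (b) and, by interpolation, (c).
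\end{proof}

\section{Construction of barriers}\label{sec:bar}

We prove Proposition \ref{prop:barrier}. In both constructions $\psi(0,\theta)=\log\phi(\theta)$ for $\theta>0$. On the line $s=0$ the expression $\cH$ contains only $\theta$-derivatives, and it vanishes there by the equation for $V$.

\subsection{Barriers for \texorpdfstring{$p>2$}{p>2}}

Let $\chi$ be as in Lemma \ref{lem:V}, and define $\zeta$ near $0$ by $\zeta(i\theta)=i\chi(\theta)$. It is odd and real on the real axis. With $\tau=\tanh\zeta$ and $T=\tanh\omega$, equation \eqref{ode} becomes
\begin{equation}\label{code}
\zeta'=\frac{N}{P-\tau^2},\qquad N=P\alpha-\beta\tau^2+(n-3)\tau T .
\end{equation}
For finite $T$ this equation is regular at $\zeta=0$ and at $\zeta=i\pi/2$, where $\zeta'=\alpha$ and $\zeta'=\beta$ respectively.

\begin{lemma}\label{lem:cont}
For $p\ge2$, $\zeta$ extends holomorphically to $S$. For $s>0$ and $\theta>0$,
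\begin{equation}\label{pick}
\re\zeta>0,\qquad0<\im\zeta\le\theta,\qquad\arg\tau\ge\arg T .
\end{equation}
As $s\to+\infty$, $\tau$ tends uniformly to some $\tau_\infty\in(0,1]$. If $\tau_\infty=1$, then $p\ge4$ and $\zeta'\to\frac{p-4}{p-2}$.
\end{lemma}

\begin{proof}
Call $p$ \emph{good} if $\zeta$ extends to $S$ with $0<\im\zeta<\pi/2$ for $\theta>0$. The value $p=2$ is good, since then $\alpha\beta=n-2$ and $\tau=\alpha T$.

\emph{Step 1: large $s$.} On the positive real axis $N>0$, because $dN/ds=(n-3)\tau T'>0$ at a first zero. So $\tau$ increases to a limit $\tau_\infty$. For $T=1$, $N$ is a concave quadratic in $\tau$ with value $p-4$ at $\tau=1$. Hence $\tau_\infty<1$ is its positive root if $p<4$, and $\tau_\infty=1$ otherwise. The right side of $\tau'=(1-\tau^2)N/(P-\tau^2)$ is regular and vanishes at $(\tau,T)=(\tau_\infty,1)$. Integrating along vertical segments, we extend $\zeta$ to $\{s\ge s_0,\ |\theta|\le\pi/2\}$, with $\tau\to\tau_\infty$ uniformly. Also $\zeta'$ tends to $0$ if $p<4$, and to $\frac{p-4}{p-2}<1$ otherwise. For large $s_0$, therefore, $\re\zeta>0$ and $|\im\zeta|<\pi/2$ on this set. By Dini's theorem, $s_0$ can be chosen locally uniformly in $p$. At a zero of $\im\zeta$ in this set with $0<\theta<\pi/2$ we have $\im\zeta'>0$. Thus positivity of $\im\zeta$ at $s_0+i\theta$ persists to the right.

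\emph{Step 2: the only obstruction.} Let $p>2$ not be good. Let $\theta_0<\pi/2$ be maximal such that $\zeta$ is holomorphic for $|\theta|<\theta_0$, with $0<\im\zeta<\pi/2$ for $0<\theta<\theta_0$. Step 1 shows that $\theta_0>0$. We claim that $\zeta$ extends to the line $\theta=\theta_0$ and equals $i\pi/2$ at a point of it with $|s|\le s_0$.

Since $\zeta'$ is bounded where $|\re\zeta|$ is large, $\zeta$ is bounded on bounded sets. Let $I$ be a primitive of $P\cosh^2-\sinh^2$. By \eqref{code}, $I\circ\zeta$ is Lipschitz on bounded sets. So the cluster set of $\zeta$ at a point $\omega_0$ of the line is connected and finite, and $\zeta$ has a limit $\zeta_0$ there. Put $\tau_0=\tanh\zeta_0$. If $\tau_0^2=P$, then $\im\zeta_0=\pi/2$ and
$$
\frac{(\zeta-\zeta_0)^2}{\omega-\omega_0}\to c_0=\frac{N}{\tau_0(P-1)},\qquad\im c_0=\frac{(n-3)\im T}{P-1}>0 .
$$
Then $(\zeta-\zeta_0)^2$ is positive somewhere on a small lower half circle about $\omega_0$. At that point $\im\zeta=\pi/2$, a contradiction. Hence the equation is regular at $(\omega_0,\zeta_0)$, and $\zeta$ extends across the line. By maximality and Step 1, $\im\zeta_0\in\{0,\pi/2\}$ for some $\omega_0$ with $|s|\le s_0$. There $\im\zeta$ has an extremum along the line, so $\zeta'$ is real. As $T$ is not real, \eqref{code} forces $\tau_0\in\{0,\infty\}$. If $\zeta_0=0$, then $\zeta'=\alpha$, and $\im\zeta<0$ just below $\omega_0$. So $\zeta_0=i\pi/2$.

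\emph{Step 3: good values satisfy \eqref{pick}.} The map $T\mapsto\tau$ sends the upper half plane into itself, and $\tau/T\to(n-2)/\beta$ as $T\to i\infty$. By the Nevanlinna representation, $\beta\im\tau\ge(n-2)\im T$. Where $\re\zeta=0$ we have $\tau=iy$ with $y>0$, and
$$
(P+y^2)\re\zeta'=P\alpha+\beta y^2-(n-3)y\im T>0 .
$$
Hence $\re\zeta>0$ for $s>0$. The other two inequalities follow from the maximum principle for the bounded harmonic functions $\theta-\im\zeta$ in $\{0<\theta<\pi/2\}$ and $\arg\tau-\arg T$ in the first quadrant of the $T$-plane.

\emph{Step 4: every $p\ge2$ is good.} The good set is closed by Vitali's theorem and the open mapping theorem. Suppose that values $p_k$ which are not good converge to a good $p$. By Step 2 and symmetry, $\zeta_k(\omega_k)=i\pi/2$ for some $\omega_k\in S$ with $0\le\re\omega_k\le s_0$. We may assume $\omega_k\to\omega_*$. The Briot--Bouquet solutions are injective in a fixed disc about $i\pi/2$ and fix its center, so $\omega_*\ne i\pi/2$. Thus \eqref{code} is regular at $(\omega_*,i\pi/2)$, and near $\omega_*$ the $\zeta_k$ converge to a solution
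$$
i\pi/2+\beta(\omega-\omega_*)+O(|\omega-\omega_*|^2).
$$
In particular $\omega_*$ is not real. By Vitali's theorem this solution equals $\zeta$ below the height of $\omega_*$. If $\re\omega_*=0$, this contradicts $\chi<\pi/2$. If $\re\omega_*>0$, it contradicts $\re\zeta>0$. So the good set is also open in $[2,\infty)$.
\end{proof}

Let $\psi$ be the real part of a primitive of $z=\alpha\coth\zeta$. The only pole of $z$ in $S$ is at $0$, with residue $1$, so $\psi$ is well defined and even in $s$ and $\theta$. The function $\zeta$ cannot accumulate at $0$ on the line $\theta=\pi/2$: it would extend there with $\zeta'=\alpha$, and have negative imaginary part just below. Together with Lemma \ref{lem:cont}, this gives (B1). Condition (B3) follows from $\coth\zeta-1\ge2e^{-2\zeta}$ for $\zeta>0$ and $\frac{p-4}{p-2}<\frac{p-3}{p-1}$.

Since $D^2\psi[\xi]=\re(z'\xi^2)$ and $Z=\alpha^2/\sinh^2\zeta$, equation \eqref{code} gives the identity
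$$
\cP=\re\Big(P+z'\,\frac{Pz^2-\alpha^2}{Z^2}-\frac{\kappa\alpha}Z\Big)=-\frac{n-3}{2\alpha}\re(\sinh2\zeta\,\tanh\omega).
$$
This is negative for $\theta=0$. Now let $s,\theta>0$, and write $2\omega=A+i\Theta$ and $2\zeta=A_1+i\Theta_1$. Then
$$
\frac{\psi_\theta}{|Z|}=\frac{\sin\Theta_1}{2\alpha},\qquad\frac{\alpha^2+|z|^2}{|Z|}=\cosh A_1,\qquad T=\frac{\sinh A+i\sin\Theta}{\cosh A+\cos\Theta}.
$$
After clearing denominators, $\cH\le0$ is equivalent to
\begin{equation}\label{trans}
\cosh A_1(1+\cosh A\cos\Theta)-\cosh A-\cos\Theta\le\sinh A\sinh A_1\sin\Theta\cot\Theta_1 .
\end{equation}
By \eqref{pick}, we have $A_1>0$, $0<\Theta_1\le\Theta$, and $\sin\Theta_1\ge\lambda\sin\Theta$, where $\lambda=\sinh A_1/\sinh A$.

If $A_1\le A$, use $\cot\Theta_1\ge\cot\Theta$. The left side of \eqref{trans} minus the right side is then at most $\cos\Theta\,(\cosh(A-A_1)-1)+\cosh A_1-\cosh A$. This is nonpositive, since $\cosh-1$ is superadditive.

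If $A_1>A$, then $\lambda>1$, which forces $m=-\cos\Theta>0$. Put $d=\cosh A_1-\cosh A$, so that $(\lambda^2-1)\sinh^2A\ge2d$. The left side of \eqref{trans} equals $-m\sinh^2A+d(1-m\cosh A)$. The right side is at least
$$
-\sinh^2A\,|\cos\Theta_1|\ge-\sinh^2A\sqrt{m^2-(\lambda^2-1)(1-m^2)}\ge-m\sinh^2A+d\,\frac{1-m^2}m .
$$
Since $(1-m^2)/m\ge1-m$, \eqref{trans} follows. This proves (B2).

\subsection{Barriers for \texorpdfstring{$1<p\le2$}{1<p<=2}}\label{sec:small}

The symbols introduced here, including $c$ and $\sigma$, keep their meaning only in this subsection and in the Appendix. Let $q=2-p=1-P$. We take $\psi=F(L)$ with $L=\log|\sinh\omega|$, and write
$$
k=F',\quad y=\frac\alpha k,\quad J=\frac{d\log y}{dL},\quad\eta=y^2,\quad\varrho=1-\eta,\quad g=n-2-\beta y .
$$
For $L\le0$, $F$ is determined by $F(\log\sin\theta)=\log\phi(\theta)$. That is, $y=\tan\chi/\tan\theta$ at $L=\log\sin\theta$. So $y(-\infty)=\alpha$ and $y(0)=y_0:=(n-2)/\beta$. Here $y_0<1$, because $\beta>n-P$. We choose $y$ for $L>0$ below. Set
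$$
c=\coth\omega,\quad h=\re c,\quad\xi=\re c^2,\quad E=1-c^2,\quad W=\eta-c^2,
$$
$$
X=|E|=e^{-2L},\qquad\sigma=\frac{(\im W)^2}{|W|^2}\le1,\qquad G=X|W|-\re(E\overline W)\ge0 .
$$
Then $z=kc$, $Z=-k^2W$, $\psi_\theta=\frac12kX\sin2\theta$, $X\cos2\theta=|c|^2-1$, and $D^2\psi[\zeta]=k\re(E\zeta^2)-kJ(\re c\zeta)^2$. Therefore
\begin{align*}
k|W|^2D^2\psi[z/Z]&=-|W|^2+(\eta-\varrho)\re W+\varrho\eta(1-2\sigma)-J(|c|^4-\eta^2\sigma),\\
k|W|^2D^2\psi[i\alpha/Z]&=-\eta\big(\re W+\varrho(1-2\sigma)\big)-J\eta(h^2-\xi+\eta\sigma),\\
k|W|^2\psi_\theta K_-&=\tfrac12\big((\eta+|c|^2)(|c|^2-1)-X|W|\big)=-\re W-\varrho h^2-\tfrac12G,
\end{align*}
and $-k|W|^2\kappa\alpha\re(1/Z)=(\beta y-Pk\eta)\re W$. Adding up, we find that $\cG:=-k|W|^2\cH$ is given by
\begin{equation}\label{G}
\begin{aligned}
\cG={}&P(1-k)(|c|^4-\eta\xi)+q\varrho\xi+g(\eta-\xi)+J\big(P|c|^4+\eta(h^2-\xi)+q\eta^2\sigma\big)\\
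&+\varrho\big((n-3)h^2-2q\eta\sigma\big)+\tfrac{n-3}2G .
\end{aligned}
\end{equation}
From $\sigma|W|^2=4h^2(\im c)^2$ and $|W|^2=(|c|^2-\eta)^2+4\eta(\im c)^2$ we also get
\begin{equation}\label{hsig}
h^2\ge\sigma\Big(\eta+\frac{(|c|^2-\eta)^2}{4|c|^2}\Big)\ge\eta\sigma .
\end{equation}

For $X\ge1$ put $Y=X-1$. On the line $s=0$ we have $c^2=-Y$ and $h=\sigma=G=\cG=0$. So \eqref{ode} takes the form
\begin{equation}\label{yode}
J\,\frac{Y(PY+\eta)}{Y+\eta}=\cE(y,Y):=\frac{q\varrho Y}{Y+\eta}-P(1-k)Y+\beta(y-y_0).
\end{equation}

\begin{lemma}\label{lem:mono}
For $L\le0$ we have $J\ge0$. Consequently $k\le1$, $g\ge0$, and
\begin{equation}\label{Jbound}
J(PY+\eta)+P(1-k)(Y+\eta)\le q\varrho .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, since $y_0<1$, there is $Y_1>0$ at which $J<0$ and $y=y_1<1$. Thus $\cE(y_1,Y_1)<0$. There is $Y_2<Y_1$ with $\cE(y_1,Y_2)\ge0$: take the first return of $y$ to $y_1$ as $L$ increases, or $Y_2=0$ if there is none, in which case $y_0\le y_1$. If $y_1\le\alpha$, then $\cE(y_1,\cdot)$ is nondecreasing, a contradiction. If $y_1>\alpha$, the last earlier passage of $y$ through $y_1$ gives $Y_3>Y_1$ with $\cE(y_1,Y_3)\ge0$. This contradicts the concavity of $\cE(y_1,\cdot)$. Hence $\alpha\le y\le y_0$, and \eqref{Jbound} follows from \eqref{yode}.
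\end{proof}

For $X\ge1$ we have $\xi+Y=X-\re E\ge0$ and $|c|^4=Y^2+2(\xi+Y)$. Eliminating $g$ from \eqref{G} by \eqref{yode}, we get
\begin{equation}\label{G2}
\cG=(\xi+Y)U+J\eta(h^2+q\eta\sigma)+\varrho\big((n-3)h^2-2q\eta\sigma\big)+\tfrac{n-3}2G,
\end{equation}
where, by Lemma \ref{lem:mono},
$$
U=P(1-k)(X+\varrho)+PJ\Big(2+\frac{Y^2}{Y+\eta}\Big)+\frac{\eta(q\varrho-J\eta)}{Y+\eta}\ge0 .
$$
Suppose that $2q\le n-3$. Then $\cG\ge0$ for $X\ge1$, by \eqref{hsig}. For $X<1$ take $y\equiv y_0$. There $J=g=0$ and $\xi\ge1-X>0$. So \eqref{G}, \eqref{hsig}, and \eqref{Jbound} at $Y=0$ give $\cG\ge(q\varrho-P(1-k)\eta)\xi\ge0$.

The one remaining case, $n=4$ and $p<3/2$, is treated in the Appendix. In all cases $\cG\ge0$, $y$ is continuous, $\alpha\le y<1$, and $y$ is constant for large $L$. Thus $k>\alpha$, and (B1) and (B3) follow from $z=k\coth\omega$. As $\theta\to0$, $k|W|^2\psi_\theta K_-\to X\eta>0$, so $\cP<0$ on the real axis. This proves (B2) and completes the proof of Proposition \ref{prop:barrier}.

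\section{The reduced equation in the plane}\label{sec:plane}

In this section $n=3$ and $x=e^t(\sin\theta,\cos\theta)$.

\subsection{The direction of the gradient}

Where $Dv\ne0$, write $(v_t,v_\theta)=e^\ell\nu$ with $\nu=(\sin\chi,\cos\chi)$, and let $\tau=(\cos\chi,-\sin\chi)$. Equation \eqref{red} and the symmetry of second derivatives are together equivalent to
\begin{equation}\label{system}
\nabla\ell=(\nu\cdot\nabla\chi)\,\tau-P^{-1}\big(\tau\cdot\nabla\chi+\kappa\sin\chi+b\cos\chi\big)\,\nu .
\end{equation}
Taking the curl, we see that $\chi$ solves a uniformly elliptic equation
\begin{equation}\label{angle}
\dv\big((\nu\cdot\nabla\chi)\,\nu+P^{-1}(\tau\cdot\nabla\chi+\kappa\sin\chi+b\cos\chi)\,\tau\big)=0 .
\end{equation}
Let $\gamma>0$ and $\beta_\gamma=\kappa+P\gamma>0$. Put $N_\gamma(\chi)=P\gamma\cos^2\chi+\beta_\gamma\sin^2\chi$. Let $H_\gamma$ be the primitive of $(\gamma-\beta_\gamma)\sin\chi\cos\chi/N_\gamma$ vanishing at $0$, which is $\pi$-periodic. If $\chi=\chi(\theta)$ solves \eqref{ode}, then \eqref{system} gives $\ell_t=\gamma$ and $\ell_\theta=(\gamma-\chi')\cot\chi$, and hence
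\begin{equation}\label{amp}
\partial_\theta\big(\ell-H_\gamma(\chi)\big)=-\gamma\,b\,k_\gamma(\chi),\qquad k_\gamma=\cos^2\chi/N_\gamma .
\end{equation}
Note that $k_\gamma$ is a strictly decreasing function of $\sin^2\chi$.

We say that a solution in $\bR^2$ \emph{has growth $\gamma$} if $\osc_{B_R}v=O(R^\gamma)$ as $R\to\infty$. Such solutions arise as follows. Suppose that $v_k$ are solutions with
\begin{equation}\label{blow}
\osc_{B_{1/k}}v_k>k^{-\gamma}\osc_{B_1}v_k,
\end{equation}
and let $\gamma'>\gamma$. Let $r_k$ maximize $r^{-\gamma'}\osc_{B_r}v_k$ on $[1/k,1/2]$. Then $r_k\to0$, and a subsequence of $(v_k(r_k\cdot)-v_k(0))/\osc_{B_{r_k}}v_k$ converges to a nonconstant solution of growth $\gamma'$.

\begin{lemma}\label{lem:rado}
Let $W$ be a homogeneous solution in $\bR^2$ with exactly two zeros on $\partial B_1$, both simple. Let $v$ be a nonconstant solution whose growth is less than the degree of $W$. Then $Dv$ and $DW$ are linearly independent wherever $x\ne0$ and $DW\neq0$.
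\end{lemma}

\begin{proof}
Suppose $Dv(x_0)=cDW(x_0)\ne0$. Let $w=cW-v$, normalized by $w(x_0)=0$. If $w$ vanished near $x_0$, then by analyticity it would vanish on the connected set $\{x\neq0,\ DW\ne0\}$, contrary to the growth assumption. Near $x_0$, $w$ is an analytic solution of a linear elliptic equation. So the sets $\{w>0\}$ and $\{w<0\}$ form at least four alternating sectors at $x_0$. For large $R$, each of these sets meets $\partial B_R$ in a single arc, by the gradient estimate for $v$. By the comparison principle, each of their components in $\overline{B_R}$ meets $\partial B_R$. Thus both sets are connected in $\overline{B_R}$, which contradicts the Jordan curve theorem.

For a nonconstant solution of a planar $p$-Laplace equation with a positive Lipschitz weight, the zeros of the gradient are isolated and have nonzero index \cite{AS}; see also \cite[Sections 3 and 5]{GK}. This justifies the connectedness used above. It also shows that if $Dv(x_0)=0$, then $Dv-cDW$ vanishes near $x_0$ for small $c\ne0$, which we have just excluded.
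\end{proof}

\subsection{Proof of Proposition \ref{prop:key} for \texorpdfstring{$\mu_1=\mu_2$}{the umbilical case}}

The gradients of the rotations of $V$ take every direction at a given point. By Lemma \ref{lem:rado}, solutions of growth less than $\alpha$ are constant. So for each $\gamma<\alpha$ there is $k$ such that no solution satisfies \eqref{blow}. By iteration, every solution satisfies $|\nabla v|=o(e^{\gamma t})$ as $t\to-\infty$, for all $\gamma<\alpha$.

Let $\gamma<\alpha$ be close to $\alpha$. Put $\Pi=\ell-H_\gamma(\chi)-\gamma t$ and $\vartheta=G(\chi)-\theta$, where $G'=(P\cos^2\chi+\sin^2\chi)/N_\gamma$. By \eqref{system}, $\nabla\Pi$ is an affine function of $\nabla\chi$. Since $b=0$, \eqref{amp} shows that it vanishes when $\nabla\vartheta=0$. Hence
$$
G'\,\nabla\Pi=(\nu\cdot\nabla\vartheta)\,\tau-P^{-1}(\tau\cdot\nabla\vartheta)\,\nu-H_\gamma'\,\nabla\vartheta .
$$
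The linear map on the right has no real eigenvalues. Solving for $\nabla\vartheta$ and taking the curl, we get an elliptic equation for $\Pi$ without zeroth order term. The function $e^\Pi$ tends to $0$ at critical points and at the origin, so $\max_{\partial B_r}e^\Pi$ is nondecreasing in $r$. Letting $\gamma\to\alpha$, we obtain (a) for
$$
\cN_r(v)=r^{-\alpha}\max_{\partial B_r}|\nabla v|e^{-H_\alpha(\chi)}.
$$
The quantity maximized is a Lipschitz function of $\nabla v$ comparable to $|\nabla v|$. Thus (b) and (c) follow as in Section \ref{sec:two}. \qed

\subsection{Proof of Proposition \ref{prop:key} for \texorpdfstring{$\mu_1>\mu_2$}{the non-umbilical case}}

Now $b$ is odd, $\pi$-periodic, and positive on $(0,\pi/2)$. The right side of \eqref{ode} increases with $\gamma$. So for each $a\in\bR$ there is a unique $\gamma(a)$, continuous in $a$, such that the solution $\chi_a$ with $\chi_a(0)=a$ satisfies $\chi_a(\theta+\pi)=\chi_a(\theta)+\pi$. It crosses $\pi\mathbb Z$ and $\pi/2+\pi\mathbb Z$ upwards, so $\gamma(a)>0$ and $\beta_{\gamma(a)}>0$. The difference of two such solutions is periodic and can cross zero in only one direction. Hence their graphs are disjoint, and they foliate the $(\theta,\chi)$-plane.

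The leaf $\chi_0$ corresponds to $V$. Lemma \ref{lem:V}, with $x_1$ and $x_2$ exchanged, gives a solution $\widetilde V$ of degree $\tilde\alpha$ which is odd in $x_2$, and $\chi_{\pm\pi/2}$ correspond to $\pm\widetilde V$. The function $\chi_{\pi/2}(\theta+\pi/2)-\pi$ solves the boundary value problem of Lemma \ref{lem:V} with $b(\theta+\pi/2)<0$ in place of $b(\theta)>0$. Comparison gives $\tilde\alpha>\alpha$.

\begin{lemma}\label{lem:period}
If $a\notin\frac\pi2\mathbb Z$, then the function $\ell$ associated with $\chi_a$ is not periodic in $\theta$.
\end{lemma}

\begin{proof}
The functions $\chi_+=\chi_a$ and $\chi_-(\theta)=-\chi_a(-\theta)$ solve the same equation. By uniqueness, their difference never lies in $\pi\mathbb Z$. Their sum equals $0$ at $\theta=0$ and $\pi$ at $\theta=\pi/2$, and has positive derivative whenever it lies in $\pi\mathbb Z$. So $\sin^2\chi_+-\sin^2\chi_-=\sin(\chi_++\chi_-)\sin(\chi_+-\chi_-)$ has no zero in $(0,\pi/2)$. By \eqref{amp}, the increment of $\ell$ over an interval of length $\pi$ is $-\gamma\int_0^{\pi/2}b\,(k_\gamma(\chi_+)-k_\gamma(\chi_-))\,d\theta\ne0$.
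\end{proof}

\begin{lemma}\label{lem:liou}
Let $v$ be a nonconstant solution of growth less than $\tilde\alpha$. Then $(v(R\,\cdot)-c_R')/c_R\to V$ uniformly in $B_1$ as $R\to\infty$, for suitable $c_R\ne0$ and $c_R'$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:rado} with $W=\widetilde V$. After replacing $v$ by $-v$ if necessary, we can write $\chi(t,\theta)=\chi_{a(t,\theta)}(\theta)$, where $a$ is continuous on the cylinder and $|a|<\pi/2$. The leaves solve \eqref{angle}, so $a$ obeys the strong maximum and minimum principles. By the De Giorgi and Schauder estimates, the translates of $\chi$ in $t$ are precompact in $C^2_{\rm loc}$.

Choose $t_k\to\infty$ along which $\max_\theta a(t,\theta)$ tends to its upper limit $a_*$. A limit of the translates by $t_k$ touches $\chi_{a_*}$ from below, so it equals $\chi_{a_*}$. The maximum principle on $[t_k,t_{k+1}]$ then shows that $a\to a_*$ uniformly as $t\to\infty$. The identity $\int_0^{2\pi}\ell_\theta\,d\theta=0$ passes to the limit, so $a_*\in\{0,\pm\pi/2\}$ by Lemma \ref{lem:period}. If $a_*=\pm\pi/2$, then $\ell_t\to\tilde\alpha$, contrary to the growth of $v$. So $a_*=0$. By \eqref{system}, the claim holds on $\partial B_1$, and the comparison principle extends it to $B_1$.
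\end{proof}

The linearization of \eqref{red} at $V$ has the form
\begin{equation}\label{lin}
\dv\big(e^{(\beta-\alpha)t}\cA(\theta)\nabla w\big)=0,
\end{equation}
where $\cA$ is a smooth positive multiple of $I+(p-2)\nu\otimes\nu$. It is invariant under the reflections of $x_1$ and $x_2$, and $V$ solves it. Recall that $\beta\ge1>\alpha$.

\begin{lemma}\label{lem:lin}
If $w$ solves \eqref{lin} for $t<0$ and $|w|\le1$, then $|w-a_0-a_1V|\le Ce^{(\alpha+\sigma)t}$ for $t\le-1$, for some constants with $|a_0|+|a_1|\le C$.
\end{lemma}

\begin{proof}
We use a standard fact about elliptic equations in a half strip, with smooth coefficients independent of $t$ and no zeroth order term. Let $\Psi=e^{\gamma t}\phi_1(\theta)$, $\gamma>0$, be a positive supersolution, and let $f$ be a bounded solution vanishing on the two sides. By the Hopf lemma and the Phragm\'en--Lindel\"of principle, $|f|\le C\Psi$ for $t\le-1$. If $\Psi$ is a solution vanishing on both sides, the boundary Harnack inequality shows that the oscillation of $f/\Psi$ on $\{t\le t_0\}$ decays exponentially as $t_0\to-\infty$. Otherwise, the strong maximum principle and the Hopf lemma show the same for $\sup|f|/\Psi$.

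Write $w=w_1+w_2+w_3$, where $w_1$ is odd in $x_1$, $w_2$ is even in $x_1$ and odd in $x_2$, and $w_3$ is even in both. Taking $\Psi=V$ on $0<\theta<\pi$, we get $w_1=a_1V+O(e^{(\alpha+\sigma)t})$.

For $w_2$, consider the homogeneous solutions $e^{\alpha t}\phi=\alpha^{-1}e^\ell\sin\chi$ of degree $\alpha$ in the sector $0\le\theta\le\pi/2$, with $\chi(\pi/2)=\pi/2+\delta$ and with $\ell-H_\alpha(\chi)$ fixed at $\theta=\pi/2$. Let a dot denote $d/d\delta$ at $\delta=0$. Then $e^{\alpha t}\dot\phi$ solves \eqref{lin}, $\dot\chi>0$, and $\dot\phi(\pi/2)=0$. Since $(\dot\phi/\phi)'=-\alpha\dot\chi/\sin^2\chi$, we have $\dot\phi>0$ on $(0,\pi/2)$. At $t=\theta=0$, we have $\dot\phi=\alpha^{-1}e^\ell\dot\chi>0$, and \eqref{amp} gives
$$
e^{-\ell}\dot\phi'=\dot\ell=\alpha\int_0^{\pi/2}b\,k_\alpha'(\chi)\,\dot\chi\,d\theta<0 .
$$
So $e^{\alpha t}\dot\phi(|\theta|)$ is a positive supersolution for $|\theta|<\pi/2$, and not a solution. Hence $w_2=O(e^{(\alpha+\sigma)t})$.

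For $w_3$, define the conjugate $w^*$ on $0<\theta<\pi/2$ by
$$
(w^*_t,w^*_\theta)=e^{(\beta-\alpha)t}\big((\cA\nabla w_3)_\theta,\,-(\cA\nabla w_3)_t\big).
$$
It is constant on each side, and $\nabla w^*=O(e^{(\beta-\alpha)t})$. So we may take it to be bounded and to vanish on both sides. It solves the conjugate elliptic equation. So does the conjugate $\beta^{-1}e^{(\beta-\alpha)t}(\cA\nabla V)_\theta$ of $V$, which has degree $\beta$ and is positive for $0\le\theta<\pi/2$. Thus $w^*=O(e^{(\beta+\sigma)t})$, and $\nabla w_3=O(e^{(\alpha+\sigma)t})$.
\end{proof}

\begin{lemma}\label{lem:exp}
If $v$ is a solution with $\osc_{B_1}v\le1$, then there is a constant $a$, $|a|\le C$, such that $\osc_{B_r}(v-aV)\le Cr^{\alpha+\sigma}$ for all $r\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: solutions close to $V$.} There are $\lambda,\eta_0>0$ such that if $|v-V|\le\eta\le\eta_0$ in $B_1$, then
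$$
|v-aV-a'|\le\tfrac14\eta\lambda^\alpha\quad\text{in }B_\lambda
$$
for some $a,a'$ with $|a-1|\le C\eta$. Indeed, along any sequence with $\eta\to0$, the functions $(v-V)/\eta$ subconverge, locally in $B_1\setminus\{0\}$, to a solution of \eqref{lin}. Lemma \ref{lem:lin} gives the inequality on $\partial B_\lambda$ for a fixed small $\lambda$, and the comparison principle gives it inside. Iterating, we obtain the conclusion of the lemma whenever $|v-V|\le\eta_0$ in $B_1$.

\emph{Step 2: an alternative.} Fix $\gamma\in(\alpha,\tilde\alpha)$. There is $k\geq2$ such that every bounded solution in $B_1$ satisfies one of the following:
\begin{itemize}
\item[(i)] $\osc_{B_{1/k}}v\le k^{-\gamma}\osc_{B_1}v$;
\item[(ii)] $|(v(\rho\,\cdot)-c')/c-V|\le\eta_0$ in $B_1$, for some $\rho\in[1/k,1]$, $c\ne0$, and $c'$.
\end{itemize}
Otherwise the construction after \eqref{blow}, with $\gamma'<\tilde\alpha$, and Lemma \ref{lem:liou} would give (ii) for $v_k$ with $\rho=Rr_k$, where $R$ is large and fixed.

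Apply this alternative at the scales $k^{-j}$. If (i) always holds, take $a=0$. Otherwise let $\rho$ be the radius at which (ii) first occurs. Then $\osc_{B_r}v\le Cr^\gamma$ for $r\ge\rho$. Step 1 gives $a$ with $|a|\le C\rho^{\gamma-\alpha}$ and $\osc_{B_r}(v-aV)\le C\rho^\gamma(r/\rho)^{\alpha+\sigma}$ for $r\le\rho$. The lemma follows with $\sigma\le\gamma-\alpha$.
\end{proof}

Now set $\cN_r(v)=\sup_{\rho\le r}\rho^{-\alpha}\osc_{B_\rho}v$. Then (a) is clear, and (b) follows from Lemma \ref{lem:exp}. For (c) we may take $r=M=1$. By Lemma \ref{lem:exp}, $\rho^{-\alpha}\osc_{B_\rho}v$ varies by at most $C\rho_0^\sigma$ on $(0,\rho_0]$, and likewise for $w$. Thus $|\cN_1(v)-\cN_1(w)|\le C\rho_0^\sigma+2\eta\rho_0^{-\alpha}$, and we take $\rho_0$ to be a small power of $\eta$. \qed

\section{Proofs of Theorems \ref{thm:upper} and \ref{thm:lower}}\label{sec:proofs}

Let $r_j=2^{-j}$, $e_j=e(r_j)$, and $m_j=r_j^{-\alpha}M(r_j)$. We consider only indices with $r_j\ge\sqrt\varepsilon$, so that $\sum_je_j^\sigma\le C$ independently of $\varepsilon$. For $j\ge6$, let $v_j$ be given by Lemma \ref{lem:approx} with $r=r_j$. Both $v_j$ and $v_{j+1}$ approximate $u$ on $|x'|=r_j$. By the comparison principle,
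\begin{equation}\label{step}
|v_{j+1}-v_j|\le Ce_j^\sigma r_j^\alpha m_{j-4}\qquad\text{in }B_{r_j}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By \eqref{step} and Proposition \ref{prop:key} (c) and (a),
$$
\cN_{r_{j+1}}(v_{j+1})\le\cN_{r_{j+1}}(v_j)+Ce_j^\sigma m_{j-4}\le\cN_{r_j}(v_j)+Ce_j^\sigma m_{j-4}.
$$
By the maximum principle, $M(r_j)$ is the oscillation of $u$ on $|x'|=r_j$. So Lemma \ref{lem:approx} and (b) give $m_j\le C\cN_{r_j}(v_j)+Ce_j^\sigma m_{j-4}$. Summing from any $i\ge6$, we obtain
$$
m_j\le Cm_{i-4}+C\sum_{l=i}^je_l^\sigma m_{l-4}\qquad\text{for }j\ge i .
$$
The discrete Gronwall inequality yields
\begin{equation}\label{decay}
m_j\le Cm_{i-4}\qquad\text{for }j\ge i-4 .
\end{equation}
In particular $M(r)\le Cr^\alpha M(1)$ for $\sqrt\varepsilon\le r\le1$. The first estimate in Lemma \ref{lem:known} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
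By uniqueness and the maximum principle, $u$ and the $v_j$ are odd in $x_1$ and positive for $x_1>0$. The positive $x_1$-axis runs in $\widetilde\Omega$ from the origin to $\partial\Omega$. Let $x^r=(r,0,\dots,0)$. A Harnack chain along this axis gives $u(x^{1/2})\ge c$. For $\sqrt\varepsilon\le r\le1/2$, flatten $\Omega_{x^r,r/2}$ and extend $u$ by even reflections, as in \cite{BLY} and \cite[Section 2]{DYZ1}. This gives an equation of $p$-Laplace type in a full cylinder of radius $r/2$, with uniform structure constants. Iterating the Harnack inequality \cite{Se}, we get
\begin{equation}\label{poly}
M(r)\ge u(x^r)\ge cr^N\qquad\text{for }\sqrt\varepsilon\le r\le1/2,
\end{equation}
with $c$ and $N$ independent of $\varepsilon$.

Let $j_0$ be a large integer, and let $\varepsilon$ be small depending on $j_0$. By \eqref{poly} and the pigeonhole principle, there is $i\in[j_0,2j_0]$ with $M(r_i)\ge cM(16r_i)$, where $c$ does not depend on $j_0$ or $\varepsilon$. By Lemma \ref{lem:approx},
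$$
cM(16r_i)\le\osc_{B_{r_i}}v_i\le\osc_{B_{8r_i}}v_i\le M(16r_i).
$$
Let $L_j$ be the infimum of $v_j/V$ on $\partial B_{r_j}\cap\{x_1>0\}$. Compactness, the strong maximum principle, and the Hopf lemma give $L_i\ge c_*m_{i-4}$, with $c_*>0$ independent of $j_0$ and $\varepsilon$.

By comparison, $v_j\ge L_jV$ in $B_{r_j}\cap\{x_1>0\}$. Interpolating \eqref{step} with the $C^{1,\sigma}$ estimate and using oddness, we have $|v_{j+1}-v_j|\le Ce_j^\sigma m_{j-4}|V|$ on $\partial B_{r_{j+1}}$. Together with \eqref{decay}, this gives
$$
L_j\ge m_{i-4}\Big(c_*-C\sum_{l=i}^je_l^\sigma\Big)\ge\frac{c_*}2\,m_{i-4}\qquad\text{if }j\ge i,\ r_j\ge2^{j_0}\sqrt\varepsilon,
$$
provided that $j_0$ is large. Take the last such $j$. By Lemma \ref{lem:approx} and \eqref{decay}, $u(x^{r_j})\ge cm_{i-4}r_j^\alpha$ for large $j_0$. Now fix $j_0$. Then $m_{i-4}\ge c$ by \eqref{poly}, and $r_j$ is comparable to $\sqrt\varepsilon$. Since $u(0)=0$, the mean value theorem gives the result.
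\end{proof}

\appendix
\section{}

We complete Section \ref{sec:small}, in its notation, for $n=4$ and $1<p<3/2$. Here $\beta>7/2$, so $\eta_0:=y_0^2<1/3$.

\begin{lemma}
If $n=4$ and $1<p<3/2$, then $\cG\ge0$ for $X\ge1$.
\end{lemma}

\begin{proof}
We use the variable $t=Y/\eta$, which increases with $X$, and put
$$
a_1=J\eta(1+Pt),\qquad a_2=P(1-k)\eta(1+t),\qquad j=\frac{a_1+a_2}{q\varrho}\in[0,1].
$$
Then \eqref{yode} says that $g=q\varrho w$, where $w=t(1-j)/(1+t)$.

\emph{Step 1: $j\ge j_0:=(4-t)_+/9$.} We have $J\eta\le q\varrho j/(1+Pt)$ and $X(1+Pt)\ge1+(1-q\varrho)t$. Hence
$$
\frac{dg}{dt}=\Big(1-\frac g2\Big)\frac{J\eta}{X+J\eta t}\le\frac{2-g}{2(1-g)}\cdot\frac{q\varrho j}{1+t}.
$$
Since $\varrho$ is nondecreasing in $t$ and $0\le g\le w<1$, it follows that
$$
w'\le\frac{2-w}{2(1-w)}\cdot\frac j{1+t}.
$$
At $t=0$ this gives $j\ge1/2>j_0$. The function $w_0=t(5+t)/(9(1+t))$, which corresponds to $j_0$, satisfies the strict reverse inequality on $[0,4]$. Indeed, that amounts to the positivity of
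$$
2(t^2+2t+5)(9+4t-t^2)-(1+t)(4-t)(18+13t-t^2)=18-30t+7t^2+20t^3-3t^4 .
$$
As $20t^3-3t^4\ge8t^3\ge16t^2-8t$, this is at least $18-38t+23t^2>0$. So $w\le w_0$ on $[0,4]$.

\emph{Step 2.} By \eqref{G2} we may assume $\sigma>0$. Put $m=(1+t)/X$ and $\lambda=2-\eta m/2$. Since $X=1+\eta t$ and $\eta<1/3$, we have $m\ge3(1+t)/(3+t)\ge1$ and $\lambda\ge3/2$. Next, $|W|\ge Y+\eta$, $|c|^2\ge Y$, $\sigma|W|^2=(\im E)^2\le2X(\xi+Y)$, and $2X|W|G\ge(\im E\overline W)^2=\varrho^2\sigma|W|^2$. With \eqref{hsig}, these give
$$
\frac{\xi+Y}{\eta\sigma}\ge\frac m2(Y+\eta),\qquad\frac G{\eta\sigma}\ge\frac{\varrho^2m}2,\qquad\frac{h^2}{\eta\sigma}\ge1+f,\quad f:=\frac{(t-1)_+^2}{4t}.
$$
Inserting them in \eqref{G2}, we get
$$
\frac{\cG}{\eta\sigma}\ge J\eta\big(\lambda-P+Pm(1+t)\big)+a_2\,\frac{m(X+\varrho)}2+\varrho\Big(\frac{q\eta m}2+1-2q+f+\frac{\varrho m}4\Big).
$$
We compare the first two terms with $\lambda a_1+\lambda a_2=\lambda q\varrho j$. The first, minus $\lambda a_1$, equals
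$$
\frac{PJ\eta}X\Big(\big(1-\tfrac32\eta\big)t^2-\tfrac12\eta t\Big)\ge-\frac{P\varrho}{72}.
$$
The second, minus $\lambda a_2$, equals $a_2(t+m-3)/2$. Since $a_2\le P\varrho(1+t)/2$, this is at least $-9P\varrho/16$. Therefore
$$
\frac{\cG}{\varrho\eta\sigma}\ge1+f+\frac{\varrho m}4-q\lambda(1-j_0)-\frac35P .
$$
As $1-j_0\ge5/9$, we have $\frac35\le\lambda(1-j_0)\le2-2j_0-\eta m/4$. So it suffices to show that
$$
\frac{3(1+t)}{4(3+t)}+f\ge1-2j_0 .
$$
For $t\le1$ this reads $15-t-8t^2\ge0$. For $1\le t\le4$ it reads $t^3+8t^2-30t+27\ge0$, which holds because $9t^2-30t+27>0$. For $t\ge4$ the left side is at least $\frac{15}{28}+\frac9{16}>1$.
\end{proof}

It remains to choose $y$ for $X<1$. Let $\varrho=(1-\eta_0)X^{q/2}$ for $X_1\le X\le1$, where $X_1\in(0,1)$ is the point at which $\varrho=X$. Let $\varrho$ be constant for $X\le X_1$. Then $y_0\le y<1$, $k\le1$, and $g\le0$.

\begin{lemma}
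With this choice, $\cG\ge0$ for $X\le1$.
\end{lemma}

\begin{proof}
Recall that $1-X\le\xi\le h^2$ and $|c|^4\ge\max\{\xi^2,\eta^2\sigma\}$. Let $X_1\le X\le1$. Then $J\eta=q\varrho/2$ and $\eta-\xi\le X-\varrho\le\eta_0X\le\varrho$. In particular $P(1-k)(|c|^4-\eta\xi)\ge-P\varrho h^2$. Moreover,
$$
-g=2\Big(\frac y{y_0}-1\Big)\le\frac{\eta-\eta_0}{\eta_0}\le\frac{q\varrho\,(X^{-1/2}-1)}{\eta_0},
$$
so $g(\eta-\xi)\ge-q\varrho(\sqrt X-X)\ge-q\varrho\xi/2$. By \eqref{G} and \eqref{hsig},
$$
\frac{\cG}\varrho\ge-Ph^2+\frac q2\xi+\frac q2(h^2-\xi+\eta\sigma)+h^2-2q\eta\sigma=\frac{3q}2(h^2-\eta\sigma)\ge0 .
$$
For $X\le X_1$ we have $J=0$ and $\xi\ge\eta$. Hence $\cG/\varrho\ge q\eta+\eta\sigma-2q\eta\sigma\ge0$.
\end{proof}

\end{document}
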